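# Plane bipolar orientations weighted by left-oriented pieces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article studies random plane bipolar orientations with a weight $u\in(0,1]$ per left-oriented piece. The model interpolates between non-separable maps ($u=0$) and uniform bipolar orientations ($u=1$). We prove that the encoding walk converges to a Brownian excursion in the quadrant, whose correlation takes every value in $[-1/2,1)$ exactly once. These maps thus converge, in the peanosphere sense, to $\gamma$-Liouville quantum gravity for every $\gamma\in[\sqrt{4/3},2)$, whereas face weights with finite variance only reach $\gamma<\sqrt2$. We also find the asymptotics of the partition function, whose exponent takes every value in $(2,4]$.

## 1. Introduction

Rooted non-separable maps with $n+1$ edges are counted by Tutte's numbers $\frac{2(3n)!}{(n+1)!(2n+1)!}$, of order $(27/4)^nn^{-5/2}$ [Tu]. Plane bipolar orientations with $n$ edges are counted by the Baxter numbers, of order $8^nn^{-4}$ [Ba]. The two families are linked by *left-oriented pieces* (LOPs): each non-separable map has exactly one bipolar orientation with no LOP [Os]. Fusy [Fu] uses this link to derive bijections on maps from bijections on orientations.

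Here we keep the LOPs and give them a weight. Let
$$B_n(u)=\sum_{O\text{ with }n\text{ edges}}u^{\mathrm{lop}(O)},$$
so that $B_n(0)$ is Tutte's number and $B_n(1)$ is the Baxter number. For instance $B_5=91+u$ and $B_6=408+14u$. For $\nu\in(1/2,1]$ put
$$r=\frac1{1+\nu},\qquad s=\nu(\nu-1),\qquad t_c=\nu r^3,\qquad \cos\theta=1-\frac1{2\nu^2},\qquad \beta=\frac\pi\theta. \tag{1}$$
We prove (Theorem 14) that there is a continuous increasing bijection $u\mapsto\nu$ from $(0,1]$ to $(1/2,1]$ such that:

**(i)** the walk encoding a $u$-weighted orientation with $n$ edges, divided by $\sqrt n$, converges to a Brownian excursion in the quadrant with correlation $-\cos\theta$;

**(ii)** $B_n(u)\sim c\,t_c^{-n}n^{-1-\beta}$ for some $c>0$.

The excursion in (i) encodes a $\gamma$-quantum sphere decorated by a space-filling $\mathrm{SLE}_{16/\gamma^2}$, with $\gamma^2=4\theta/\pi$ [DMS, MS]. Convergence of the walk is what is called peanosphere convergence.

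The encoding and the case $u=1$ are due to Kenyon, Miller, Sheffield and Wilson [KMSW]. Weights on faces have been much studied since [BFR, FNS, BGW]. They give walks with independent steps, to which the results of [DW, DuW] apply. Every step points north-west or south-east, so the correlation is negative and $\gamma<\sqrt2$. Larger values of $\gamma$ are known for other models, notably Fortuin–Kasteleyn maps [Sh]; see [GKMW] for a related family with $\gamma<\sqrt2$.

With a weight on LOPs the walk has unbounded memory. In Section 3, an inclusion–exclusion in the spirit of the cluster method [GJ] trades this memory for independent steps with *signed* weights. Probabilistic theorems do not apply to such steps. In Section 4 we compute their Green function by the boundary value method of [FIM, Ra], expanding near a nodal curve as in [EP]. Sections 5 and 6 combine these estimates with the positivity of the original model.

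## 2. Preliminaries

### 2.1. Plane bipolar orientations

A *plane bipolar orientation* is an acyclic orientation of a planar map with a unique source and a unique sink, both on the outer face. Each inner face is bounded by a left and a right *lateral path*, going from the source of the face to its sink. The interior vertices of these paths are its left and right *lateral vertices*. As in [Fu], a *LOP* consists of vertices $v_1,v_2$ and inner faces $f_1,f_2$ such that:

- $v_1$ is the sink of $f_2$ and a left lateral vertex of $f_1$;
- $v_2$ is the source of $f_1$ and a right lateral vertex of $f_2$.

Write $D(t)=\sum_{n\ge1}B_n(u)t^n$, and $D_0$ for this series at $u=0$. Tutte's formula and Lagrange inversion give:

**Fact 1.** *The series $D_0$ has radius $4/27$, and $D_0(t)=\nu(1-\nu)$ at $t=(1-\nu)/(2-\nu)^3$, for $1/2\le\nu\le1$.*

### 2.2. Tandem walks

A *walk* has steps $(1,-1)$ and *face steps* $(-i,j)$ with $i,j\ge0$. Its positions are $Z_p=(X_p,Y_p)$. A *block of type $(\ell,\ell')$* is a walk in $\mathbb N^2$ from $(0,\ell)$ to $(\ell',0)$. An *excursion* is a block of type $(0,0)$.

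List the edges of an orientation, starting from the first edge of its right outer path, as follows.

- If the current edge is the leftmost ingoing edge of a vertex other than the sink, move to the rightmost outgoing edge of that vertex and record $(1,-1)$.
- If it ends the right lateral path of an inner face, move to the first edge of the left lateral path. Record $(-i,j)$, where the face has $i$ right and $j$ left lateral vertices.

**Fact 2** ([KMSW], up to a mirror). *This is a bijection between plane bipolar orientations with $n$ edges whose right and left outer paths have lengths $\ell+1$ and $\ell'+1$, and blocks of type $(\ell,\ell')$ with $n-1$ steps.*

Adding a first step $(0,\ell)$ and a last step $(-\ell',0)$ identifies these orientations, for all $\ell,\ell'$, with the excursions of length $n+1$.

### 2.3. Brownian excursions

Let $\mathcal L=\nu(\partial_X^2+\partial_Y^2-2\cos\theta\,\partial_X\partial_Y)$, with Dirichlet conditions on the quadrant. Define coordinates by
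$$\varrho\cos\phi=\frac{X+Y}{\sqrt{8\nu}\sin(\theta/2)},\qquad \varrho\sin\phi=\frac{X-Y}{\sqrt{8\nu}\cos(\theta/2)}.$$
They turn $\mathcal L$ into half the Laplacian on the wedge $|\phi|\le\theta/2$. Put $h_\sigma=\sigma^{-1-\beta}\varrho^\beta\cos(\beta\phi)e^{-\varrho^2/2\sigma}$. The *Brownian excursion* $\mathbf e$ is the continuous process on $[0,1]$ whose marginals have density proportional to
$$h_{\sigma_1}(z_1)\prod_{j<m}e^{(\sigma_{j+1}-\sigma_j)\mathcal L}(z_j,z_{j+1})\;h_{1-\sigma_m}(z_m). \tag{2}$$

## 3. From left-oriented pieces to signed walks

### 3.1. Patterns

A *pattern* of a walk $\omega$ is an interval $[p,q]$, with $0<p\le q<|\omega|$, such that
$$X_{q+1}<X_p=\min_{[p,q]}X,\qquad Y_{p-1}<Y_q=\min_{[p,q]}Y.$$
Equivalently, it is a translated block of some type $(\ell,\ell')$, preceded by a face step $(-i,j)$ with $j>\ell$ and followed by a face step $(-i',j')$ with $i'>\ell'$. Let $\mathrm{pat}(\omega)$ be the number of patterns.

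**Lemma 3.** *The LOPs of an orientation correspond bijectively to the patterns of its block, and to those of its excursion.*

*Proof.* The closed curve through $v_1,f_1,v_2,f_2$ has on one side only outgoing edges at $v_2$ and only ingoing edges at $v_1$. This side contains neither pole, so it is a bipolar orientation $N$ from $v_2$ to $v_1$. The list of edges enters $N$ across $f_1$, runs through $N$ in its own order, and leaves across $f_2$. We have $j>\ell$ and $i'>\ell'$ because $v_1$ and $v_2$ are lateral. This gives a pattern.

Conversely, replace a pattern and its two flanking steps by the steps $(-i,j-\ell)$ and $(-i'+\ell',j')$. In the orientation encoded by the new walk, the edge listed between these steps is enclosed by a LOP. Substituting for that edge the orientation encoded by the block restores the original walk. By Fact 2, the pattern comes from a LOP.

Finally, the two extra steps of the excursion flank no pattern, since $X$ and $Y$ cannot be negative. ∎

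**Lemma 4.**

(a) *Two patterns are disjoint or strictly nested. In particular $\mathrm{pat}(\omega)\le|\omega|$.*

(b) *One has $\mathrm{pat}(\omega\omega')\ge\mathrm{pat}(\omega)+\mathrm{pat}(\omega')$. Reversing time and exchanging the coordinates preserves $\mathrm{pat}$.*

(c) *Inserting an excursion $\omega'$ anywhere in a walk adds exactly $\mathrm{pat}(\omega')$ patterns.*

*Proof.* (a) Suppose $p\le p'\le q\le q'$. If $q<q'$ then $X_{q+1}\ge X_{p'}\ge X_p$, which is impossible. So $q=q'$, and symmetrically $p=p'$. Part (b) is clear.

(c) Let $\omega'$ occupy the times $[a,b]$. If a pattern has $a<p\le b$, then $Y_q>Y_{p-1}\ge Y_b$, which forces $q<b$. The case $a\le q<b$ is symmetric. All other patterns avoid or contain $[a,b]$, and correspond to those of the original walk. ∎

### 3.2. Compound steps

Let $G_t(z,z')=\sum t^{|\omega|}u^{\mathrm{pat}(\omega)}$, summed over walks in $\mathbb N^2$ from $z$ to $z'$. Put
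$$\Delta=(1-a)(1-b)-s\,ab,\qquad S(a,b)=\frac1{ab}+\frac1\Delta .$$
Give the step $(-i,j)$ the weight $[a^ib^j]\,tS$, the step $(1,-1)$ being the case $i=j=-1$. Let $R_{t,s}(z,z')$ count walks in $\mathbb N^2$ with these weights, and define $W$ by $R_{t,s}(0,0)=1+t+tW(t,s)$.

**Proposition 5.** *With $s(t)=(u-1)D(t)$, one has $G_t=R_{t,s(t)}$. In particular*
$$D=W\big(t,(u-1)D\big). \tag{3}$$
*The first identity also holds for unconstrained walks.*

*Proof.* Write $u^{\mathrm{pat}}$ as a sum over sets of marked patterns, with weight $u-1$ per mark. By Lemma 4(a), the outermost marked patterns are disjoint and the other marks lie in their blocks. The walk thus splits uniquely into *compound steps*. Each is either a step $(1,-1)$, or $m+1\ge1$ face steps separated by $m$ outermost marked blocks.

After summing over the marks inside it, each such block contributes $(u-1)D/t=s/t$. Subtract $\ell$ from the $j$ that precedes it and $\ell'$ from the $i'$ that follows it. The reduced values are arbitrary positive integers, and the reduced face steps add up to the total displacement. The generating function of these chains is therefore
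$$\sum_{m\ge0}\frac{t\,(s\,ab)^m}{((1-a)(1-b))^{m+1}}=\frac t\Delta.$$
Along a chain, $Y$ is minimal at the start and $X$ at the end. So the chain stays in $\mathbb N^2$ if and only if its endpoints do. ∎

### 3.3. The symbol

From now on $\nu,r,t_c,\theta,\beta$ are the analytic functions of $s$ given by (1), for $s$ near $(-1/4,0]$. Set $m(\xi)=1-t_cS(re^{i\xi_1},re^{i\xi_2})$. Direct differentiation gives
$$m(\xi)=\nu(\xi_1^2+\xi_2^2+2\cos\theta\,\xi_1\xi_2)+O(|\xi|^3). \tag{4}$$

**Lemma 6.** *For $-1/4<s\le0$, $\Delta$ does not vanish on $|a|,|b|\le r$, and $\operatorname{Re}m(\xi)\ge c|\xi|^2$ on $[-\pi,\pi]^2$.*

*Proof.* One has $\Delta=(1-b)(1-a\hat x(b))$ with $\hat x(b)=1+sb/(1-b)$. For $|b|\le r$, $|\hat x(b)|\le2-\nu<1/r$. This proves the first claim.

By (4), it remains to show $\operatorname{Re}m>0$ for $\xi\ne0$. Write $\xi_1,\xi_2=\varphi\pm\psi$ with $\cos\varphi=1-e\ge0$, and let $q=\sin^2\varphi=2e-e^2$. Then
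$$\Delta/r^2=e^{i\varphi}\big(X-i\nu(1+2\nu)\sin\varphi\big),\qquad X=(2+3\nu)\cos\varphi-2(1+\nu)\cos\psi .$$
Hence $X\ge X_0:=\nu-(2+3\nu)e$. With $K=1/\nu+2q$, the sign of $\operatorname{Re}m$ is that of
$$F=KX^2-(1-e)X+Z,\qquad Z=2\nu^2(1+2\nu)\,q\,\big(1+(1+2\nu)q\big)\ge2\nu q(1+2q).$$
If $q\ge1/8$, then $F\ge Z-\nu/4>0$. If $q<1/8$, minimizing $F-(X-X_0)$ over real $X$ and using $\nu\ge1/2$ gives
$$\frac{F-(X-X_0)}\nu\ge1-7e+2q+4q^2-\Big(1-\frac e2\Big)^2(1-q+q^2)\ge3q^2-qe-\frac{13}4e^2 .$$
Since $15e/8\le q\le2e$, this is positive for $e>0$. For $e=0$ we get $F\ge X-X_0$, which is positive unless $\xi=0$. ∎

*Tilting* a walk by $r$ means multiplying its weight by $r^{Y-X}$, where $(X,Y)$ is its displacement. After tilting, $R$ is the inverse on $\ell^2(\mathbb N^2)$ of the compression of the convolution with symbol $1-tS(re^{i\xi_1},re^{i\xi_2})$. On
$$\Omega=\{(t,s):\ -1/4<s\le0,\ 0\le t<t_c(s)\}$$
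this symbol has positive real part. So the inverse exists, and continues $R$ holomorphically to a neighbourhood of $\Omega$.

Fix $s_*\in(-1/4,0]$ and put $\tau=1-t/t_c(s)$. For a small $\delta>0$, let $\mathcal S$ be the set of complex $(t,s)$ close to $(t_c(s_*),s_*)$ with $|\arg\tau|\le\pi/2+\delta$. Functions on $\mathbb N^2$ are row vectors, extended by zero before taking the discrete gradient $\nabla$.

**Lemma 7.** *On $\mathcal S$, the tilted operator satisfies $\|R\|\le C/|\tau|$ and $\|\nabla(\psi R)\|\le C|\tau|^{-1/2}\|\psi\|$, and the symbol has modulus at least $c|\tau|$. This remains true if the tilt of each coordinate is changed by at most $c|\tau|^{1/2}$.*

*Proof.* The symbol is $\tau+(1-\tau)m(\xi)$. By Lemma 6, $m$ has modulus of order $|\xi|^2$ and lies in a sector of half-angle less than $\pi/2$, also for complex $s$ near $s_*$. After a rotation, the symbol therefore has real part at least $c(|\xi|^2+|\tau|)$. A change $\alpha$ of tilt adds $O(|\alpha||\xi|+|\alpha|^2)$. The bounds follow from Plancherel's formula and the Lax–Milgram lemma. ∎

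## 4. Signed walks ending at the corner

Let $g(i,j)=r^{i-j}R_{t,s}((i,j),0)$. By symmetry, the tilted value of $R(0,(i,j))$ is $g(j,i)$.

**Proposition 8.** *The following holds on $\mathcal S$.*

(a) $|g(z)|\le C(1+|z|)^{-\operatorname{Re}\beta(s)}\exp(-c|\tau|^{1/2}|z|)$.

(b) *Each $g(z)$ has a limit as $(\tau,s)\to(0,s_*)$.*

(c) *There is $A\ne0$ with the following property. If $n\tau\to\lambda\neq0$, $s-s_*=O(\tau)$, and $z/\sqrt n$ tends to the point with coordinates $(\varrho,\phi)$, $\varrho>0$, then*
$$n^{\beta/2}g(z)\to A\,\lambda^{\beta/2}K_\beta(\sqrt{2\lambda}\,\varrho)\cos\beta\phi,$$
*where $\beta=\beta(s_*)$ and $K_\beta$ is the modified Bessel function.*

The rest of this section is the proof.

### 4.1. The functional equation

Take $(t,s)\in\Omega$ and $f=(rx)^i(y/r)^j$. Let $Q(x,y)$ count signed walks from $(i,j)$ by their endpoint, normalized so that the empty walk contributes $f$. It is holomorphic on the bidisc $|x|<1/r$, $|y|<r$. Put
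$$U(x)=Q(x,0),\qquad V(y)=\hat x(y)\,Q(\hat x(y),y),\qquad \Pi=(1-y)(x-\hat x(y)),\qquad \Lambda=\Pi-tx.$$
Removing the last step gives $Q=f+t(x/y)(Q-U)+t(xQ-V)/\Pi$. On the curve $tS(1/x,y)=1$, that is $tx\Pi=y\Lambda$, this becomes
$$\Lambda\,U(x)+t\,V(y)=\Pi f. \tag{5}$$
A walk enters the corner by a step $(-i',0)$, of weight $t$. Hence $g(z)=\mathbf 1_{z=0}+tU(1)$.

### 4.2. Uniformization

Put $\varepsilon=(\pi-\theta)/4$, so that $\cos2\varepsilon=1/(2\nu)$. At $\tau=0$ the curve has a node at $(1/r,r)$, and substitution shows that it is parametrized by
$$x=\frac1r\,\frac{\cos v+\cos3\varepsilon}{\cos v+\cos\varepsilon},\qquad y=r\,\frac{\cos(v-\theta)-\cos\varepsilon}{\cos(v-\theta)-\cos3\varepsilon}. \tag{6}$$

To deform (6), let $k=e^{-L}$ be small and $\chi(v)=\sum_{n\in\mathbb Z}\sec(v+inL)$. This is a multiple of Jacobi's function $\mathrm{dc}$, with periods $2\pi$ and $iL$. By Euler's addition formula, $X=\chi(v)$ and $Y=-\chi(v-\theta)$ satisfy
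$$X^2+Y^2+2c_2XY=c_3X^2Y^2+c_4.$$
The coefficients are holomorphic in $(k,\theta)$, with $c_2=\cos\theta+O(k)$, $c_3=\sin^2\theta+O(k)$ and $c_4=16k\sin^2\theta+O(k^2)$.

Symmetric biquadratic curves form a projective space of dimension five. At $k=0$, applying the three infinitesimal Möbius maps to both variables produces the monomials $X+Y$, $X^2Y^2$ and $XY(X+Y)$ in a triangular way, because $\cos\theta\ne\pm1$. Varying $\theta$ and $k$ then produces $XY$ and $1$. By the inverse function theorem, for $(\tau,s)$ near $(0,s_*)$ our curve is parametrized by
$$1/x=\mathsf M(\chi(v)),\qquad y=\mathsf M(-\chi(v-\theta)).$$
Here $k$, $\theta$ and the Möbius map $\mathsf M$ are holomorphic in $(\tau,s)$, real for real parameters, and give (6) at $\tau=0$. Until the end of this section, $\theta=\theta(s)+O(\tau)$ is this deformed angle and $\beta=\pi/\theta$. Note that $x$ is even in $v$, and $y$ is invariant under $v\mapsto2\theta-v$.

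Let $\ell=\operatorname{Re}L$, let $d(v)$ be the distance from $\operatorname{Im}v$ to $\ell\mathbb Z$, and let $\zeta=e^{i(v-\theta/2)}$. For $0<\operatorname{Im}v<\ell$ and $d(v)$ large, the series defining $\chi$ gives
$$\log(rx)\simeq-c_1\big(e^{i\theta/2}\zeta+e^{-i\theta/2}k/\zeta\big),\qquad \log(y/r)\simeq-c_1\big(e^{-i\theta/2}\zeta+e^{i\theta/2}k/\zeta\big), \tag{7}$$
with $c_1=2(\cos\varepsilon-\cos3\varepsilon)$ and errors $O(e^{-2d}+|\tau|)$. Inserting (7) in (4) at $|\zeta|=|k|^{1/2}$ yields $\tau\sim4\nu c_1^2\sin^2\theta\cdot k$. In particular the errors are $O(e^{-2d})$.

### 4.3. The contour

Put $c_0=\cos\varepsilon\cos2\varepsilon<\sin(\theta/2)$. At $(\tau,s)=(0,s_*)$, formula (6) shows that $|x|<1/r$ means $\operatorname{Re}\cos v>-c_0$, and $|y|<r$ means $\operatorname{Re}\cos(v-\theta)>c_0$. Consider the upward curve
$$\Gamma_0:\quad\operatorname{Re}v=\theta/2+\arcsin\big(c_0/\cosh(\operatorname{Im}v)\big).$$
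The closed strip between $-\Gamma_0$ and $\Gamma_0$ lies in the first region. The closed strip between $\Gamma_0$ and $2\theta-\Gamma_0$ lies in the second. The point $v_1=\theta-\varepsilon\in(0,\theta)$, where $(x,y)=(1,0)$, lies in both regions. Bending $\Gamma_0$ near the real axis if needed, we assume that $v_1$ is on its left.

Let $\tilde\Lambda=\Lambda/(x-x(0))$. By (6), $\tilde\Lambda$ is a constant times
$$\frac{\cos^2\frac{v-3\varepsilon}2\,\cos\frac{v+7\varepsilon}2}{\cos\frac{v+\varepsilon}2\,\sin^2\frac v2}.$$
Its zeros are $3\varepsilon-\pi$ (double) and $\pi-7\varepsilon$. Its poles are $0$ (double) and $-\pi-\varepsilon$. All lie between $\Gamma_0-2\pi$ and $\Gamma_0$; for $\pi-7\varepsilon<\theta$, this is because it is a pole of $y$. For such a point $P$, the argument of $\sin\frac{v-P}2$ varies by $\pi-\theta/2+P$ along $\Gamma_0$. The zeros and the poles have the same sum, so $\tilde\Lambda$ has winding number zero.

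For parameters in $\mathcal S$, let $\Gamma$ be the $iL$-periodic contour defined as follows. It follows $\Gamma_0$ up to a large fixed height, in both directions. In between these pieces it follows the curve where $\zeta-k/\zeta$ is real and $\operatorname{Re}(\zeta+k/\zeta)>0$. On that curve $\zeta+k/\zeta=\sqrt{(\zeta-k/\zeta)^2+4k}$ has real part of order $e^{-d}$. By (7), and by continuity on the compact part,
$$|rx|,\ |y/r|\le\exp(-ce^{-d(v)})\quad\text{on }\Gamma. \tag{8}$$
Also $\log\tilde\Lambda$ is periodic near $\Gamma$, and equals a constant plus $O(e^{-d})$.

Let $\mathcal D_-$ be the strip between $-\Gamma$ and $\Gamma$, and $\mathcal D_+$ the strip between $\Gamma$ and $2\theta-\Gamma$. For real parameters, the same estimates give $|x|<1/r$ on $\mathcal D_-$ and $|y|<r$ on $\mathcal D_+$. The point $(1,0)$ is on the curve for all parameters, and we keep the name $v_1$ for it.

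### 4.4. The solution

Let $w=\cos\beta v$. For $F$ periodic and holomorphic near $\Gamma$, put
$$\mathcal CF(v)=\frac1{2\pi i}\int_\Gamma F(v')\,\frac{(w-1)\,dw'}{(w'-w)(w'-1)}. \tag{9}$$
Let $\Phi=\mathcal CF$ on $\mathcal D_-$ and $\Psi=-\mathcal CF$ on $\mathcal D_+$. Then $\Phi$ is even, $\Phi(0)=0$, $\Psi$ is invariant under $v\mapsto2\theta-v$, and $\Phi+\Psi=F$ on $\Gamma$.

Both functions are $iL$-periodic. Indeed, the increments of $\Phi$ and $-\Psi$ under $v\mapsto v+iL$ glue into a $2\theta$-periodic entire function of at most linear growth. This function is constant, and it vanishes at $-iL/2$ because $\Phi$ is even. Moreover $(\Phi,\Psi)$ is the only periodic pair with these properties, since the difference of two such pairs glues into a doubly periodic entire function.

Applying this to $\log\tilde\Lambda$ gives $\tilde\Lambda=H_+/H_-$, where $H_-=e^{-\Phi}$ and $H_+=e^{\Psi}$. For real parameters, (5) now reads
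$$\frac{(x-x(0))\,U}{H_-}+\frac{tV}{H_+}=\frac{\Pi f}{H_+}\quad\text{on }\Gamma .$$
By uniqueness,
$$g(z)=\mathbf 1_{z=0}+\frac{t\,H_-(v_1)}{1-x(0)}\;\mathcal C\Big(\frac{\Pi f}{H_+}\Big)(v_1). \tag{10}$$
Both sides are holomorphic, so (10) holds throughout $\mathcal S$.

Away from its pole, which is avoided by moving the contour, the kernel in (9) is $O(\min(1,|w/w'|))$. Recall that $\log\tilde\Lambda$ is a constant plus $O(e^{-d})$. Dominated convergence then gives three facts as $(\tau,s)\to(0,s_*)$:

- $H_-(v_1)$ has a nonzero limit;
- $H_+^{\pm1}$ is uniformly bounded on $\Gamma$, and converges pointwise;
- $H_+(v)$ tends to a nonzero constant if moreover $d(v)\to\infty$.

By (8), the integral in (10) is at most
$$C\int_0^\infty e^{-\eta\operatorname{Re}\beta}\exp\big(-c|z|e^{-\operatorname{dist}(\eta,\ell\mathbb Z)}\big)\,d\eta .$$
This proves (a), and dominated convergence proves (b).

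Under the assumptions of (c), only the heights $\pm\ell/2+O(1)$ contribute at leading order. There $\Pi/H_+$ tends to a nonzero constant, and the kernel is asymptotic to $(1-w(v_1))\,d(1/w')$. At height $\ell/2$ one has $1/w'\sim2i\zeta^\beta$. One period lower, $1/w'\sim-2i(k/\zeta)^\beta$. Put $\zeta=\sqrt k\,e^p$. By (7), $f$ tends to $\exp(-\sqrt{2\lambda}\,\varrho\cosh(p+i\phi))$. Hence $g(z)$ is, to leading order, a nonzero constant times
$$k^{\beta/2}\int e^{-\sqrt{2\lambda}\varrho\cosh(p+i\phi)}\cosh(\beta p)\,dp=2k^{\beta/2}K_\beta(\sqrt{2\lambda}\,\varrho)\cos\beta\phi .$$
This proves (c). ∎

## 5. The critical point

Fix $u\in(0,1]$. Let $t_*$ be the supremum of the $t$ such that $D(t)$ converges and $(t',s(t'))\in\Omega$ for all $t'\le t$. Let $s_*=\lim_{t\uparrow t_*}s(t)$. By Pringsheim's theorem, the series $G_t(z,z')$ converge and equal $R_{t,s(t)}(z,z')$ for $t<t_*$. Put $J=1+(1-u)\,\partial_sW$.

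**Lemma 9.** *One has $s_*>-1/4$ and $t_*=t_c(s_*)$, and $J\ge1$ along the path $(t,s(t))$.*

*Proof.* The identity
$$\nu(2-\nu)^3-(1-\nu)(1+\nu)^3=(2\nu-1)^3 \tag{11}$$
and Fact 1 show that the path for $u=0$ stays in $\Omega$ for $t<4/27$. The path for $u>0$ starts at larger values of $s$. It cannot meet the path for $u=0$, since $u=1+s/W$ by (3). Hence $s_*\ge-D_0(t_*)$.

There is an excursion of length $6$ with exactly one pattern. Insert it at any set of times of an excursion without pattern. By Lemma 4(c) this is injective, so $t_*(1+ut_*^6)\le4/27$. Thus $t_*<4/27$ and $s_*>-1/4$.

Differentiating (3) in $u$ gives $J\cdot(D-(1-u)\partial_uD)=D$. So $J$ does not vanish, it stays positive by continuity, and $\partial_uD\ge0$ gives $J\ge1$. If $(t_*,s_*)$ were in $\Omega$, the implicit function theorem would continue $D$ past $t_*$. Pringsheim's theorem would then contradict the definition of $t_*$. ∎

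Each first derivative of $R(0,0)$ has the form $\sum R(0,z)\,T(z,z')\,R(z',0)$, where the tilted kernel $T$ decays exponentially. Since $\beta(s_*)>1$, Proposition 8(a,b) shows that $W$, $\partial_tW$ and $\partial_sW$ have limits at $(t_*,s_*)$ within $\mathcal S$. As $s'(t)=(u-1)\partial_tW/J$, the limit
$$\kappa=-\lim_{t\uparrow t_*}t\,\frac{d}{dt}\,\tau(t,s(t))$$
exists. Since $(r,r)$ is a critical point of $S$, $\kappa$ is also the limit of $t\frac d{dt}\big[tS(r,r)\big]$ along the path, with $r$ held fixed.

**Lemma 10.** *One has $\kappa>0$.*

*Proof.* Fix $t<t_*$. Give unconstrained walks from the origin the weight $t^{|\omega|}u^{\mathrm{pat}(\omega)}$, tilted by $r(s(t))$. By Proposition 5 and Pringsheim's theorem, their total weight is $1/\tau$. Apply $1+t\partial_t$ at fixed tilt, which counts walks cut in two. This gives
$$\tau-t\,\frac{d\tau}{dt}=\mathbb E[u^N]\ge u^{\mathbb EN}.$$
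Here $N$ is the number of patterns that contain the junction time of two independent walks.

Such a pattern is formed by a face step and a walk $\omega_1$ that end the first walk, and a walk $\omega_2$ and a face step that begin the second. The concatenation $\omega_1\omega_2$ is a block. By Lemma 4(b), the probability of a given suffix or prefix is at most its weight. Summing the tilts over the two reduced face steps costs at most $(1-r)^{-4}$. Therefore
$$\mathbb EN\le C\sum_zG_t(0,z)G_t(z,0),$$
which stays bounded as $t\uparrow t_*$, by Proposition 8(a). ∎

**Lemma 11.** *The function $s(t)$ continues analytically to a small sector $|\arg(t_*-t)|\le\pi/2+\delta/2$ at $t_*$, where $\tau\sim\kappa(1-t/t_*)$ and $s-s_*=O(\tau)$. Outside any fixed neighbourhood of $t_*$, $G_t$ continues to a disc of radius larger than $t_*$, and $|G_t(z,z')|\le CG_{t'}(z,z')$ there for a fixed $t'<t_*$.*

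*Proof.* Consider the disc $|s-s_*-s'(t_*)(t-t_*)|\le\eta|t-t_*|$, with $\eta$ small. By Lemma 10, $(t,s)\in\mathcal S$ on this disc, and $W$ differs from its linearization by $o(|t-t_*|)$. Since $J\ge1$, Rouché's theorem gives a unique solution of $s=(u-1)W(t,s)$ in the disc.

By Lemma 4(c), steps $(0,0)$ do not affect patterns. Hence $G_t=(1-t)^{-1}\tilde G_{t/(1-t)}$, where $\tilde G$ counts walks without such steps. The second claim follows because $|t/(1-t)|<t_*/(1-t_*)$ for $|t|\le t_*$, $t\ne t_*$. The same argument applies to unconstrained walks. ∎

## 6. The scaling limit

From now on the quantities (1) are taken at $s_*$.

### 6.1. Walks of fixed length

Let $P_N(z,z')=t_*^N[t^N]G_t(z,z')$, tilted by $r$. These numbers are nonnegative. Lemma 4(b) gives $P_{N+N'}\le P_NP_{N'}$ entrywise. Put $a_N=\|P_N(0,\cdot)\|=\|P_N(\cdot,0)\|$. We embed $\ell^2(\mathbb N^2)$ isometrically in $L^2$ of the quadrant by step functions of mesh $n^{-1/2}$.

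**Lemma 12.** *Let $N\geq1$ and $x\ge0$.*

(a) *The part of $P_N$ with $|z-z'|\ge x$ has norm at most $Ce^{-cx/\sqrt N}$.*

(b) $\|\mathbf 1_{|z|\ge x}P_N(0,\cdot)\|\le CN^{-(1+\beta)/2}e^{-cx/\sqrt N}$. *In particular $P_N(0,0)\le CN^{-1-\beta}$.*

(c) *Let $N/n\to\sigma>0$. If $\psi_n\to\psi$ weakly, then $\psi_nP_N\to\kappa^{-1}e^{\sigma\mathcal L/\kappa}\psi$ weakly. Moreover $n^{(1+\beta)/2}P_N(0,\cdot)\to A'h_{\sigma/\kappa}$ strongly, with $A'\ne0$.*

*Proof.* Extract coefficients along the usual Hankel-type contour [FO] in the domain of Lemma 11, at distance $1/N$ from $t_*$. The part of the contour away from $t_*$ contributes exponentially little. Near $t_*$ the tilts $r(s(t))$ and $r$ differ by $O(\tau)$, which is harmless in Lemma 7 and Proposition 8.

By Lemma 7, unconstrained walks of length $N$ have bounded total weight under any additional exponential tilt of size $c/\sqrt N$. This gives (a), by positivity. Lemma 7 and Proposition 8(a) also give
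$$\|\nabla(\psi P_N)\|\le CN^{-1/2}\|\psi\|,\qquad P_N(0,z)\le CN^{-1}(1+|z|)^{-\beta}e^{-c|z|/\sqrt N}. \tag{12}$$

The second bound in (12) is too weak near the corner. There we use $P_N\le P_{\lfloor N/2\rfloor}P_{\lceil N/2\rceil}$, the first bound, and the Poincaré inequality from the boundary of the quadrant. For fixed $\eta>0$ and large $N$ they give
$$\|\mathbf 1_{|z|<\eta\sqrt N}P_N(0,\cdot)\|\le C\eta\,a_{\lfloor N/2\rfloor}. \tag{13}$$
Hence $a_N\le C\eta\,a_{\lfloor N/2\rfloor}+C_\eta N^{-(1+\beta)/2}$. Taking $\eta$ small yields $a_N=O(N^{-(1+\beta)/2})$. Together with (12), this proves (b).

For (c), take $t=t_*e^{-\lambda/n}$ on the contour. By Lemma 7, $n^{-1}\psi_nR$ is bounded in the rescaled discrete $H^1$ norm. Its weak limits vanish outside the quadrant, so they lie in $H^1_0$. Testing against smooth functions and using (4) shows that they equal $(\kappa\lambda-\mathcal L)^{-1}\psi$. Integrating along the contour gives the first claim.

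The limit in Proposition 8(c) is a nonzero multiple of the Laplace transform of $\sigma\mapsto h_\sigma$. So the rescaled $P_N(0,\cdot)$ converges pointwise, and (12) and (13) make the convergence strong. ∎

### 6.2. Tightness

Let $\mu_n$ be the measure on continuous paths on $[0,1]$ that gives mass $n^{1+\beta}t_*^nu^{\mathrm{pat}(\omega)}$ to each excursion $\omega$ of length $n$, linearly interpolated and divided by $\sqrt n$. Its total mass is bounded, by Lemma 12(b).

**Lemma 13.** *The sequence $(\mu_n)$ is tight, and $\mu_{n+1}(F)-\mu_n(F)\to0$ for every bounded continuous $F$.*

*Proof.* Let $[p,p+N]$ be an interval with $N\le n/4$. Assume that it either touches an end of $[0,n]$ or is at distance at least $N$ from both ends. Cutting the walk at $p$ and $p+N$, Lemmas 4(b) and 12 give
$$\mu_n\big(|Z_{p+N}-Z_p|\ge x\big)\le C(n/N)^{1+\beta}e^{-cx/\sqrt N}.$$
Take $x=\sqrt n\,(N/n)^{1/4}$ and sum over dyadic intervals of length $N\le\eta n$, counted from the nearer end. The sum tends to $0$ with $\eta$, uniformly in $n$. Chaining gives tightness.

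The mass of the excursions with exactly $j$ steps $(0,0)$ is at most
$$Cn^{1+\beta}\binom njt_*^j(1-t_*)^{n-j},$$
because $\tilde G(0,0)$ converges at $t_*/(1-t_*)$. So $j=t_*n+o(n)$ outside a set of vanishing mass. Excursions of length $n+1$ with a distinguished step $(0,0)$ correspond to excursions of length $n$ with a distinguished time. By tightness, deleting that step changes $F$ by $o(1)$. Thus $t_*n\,\mu_{n+1}(F)=t_*n\,\mu_n(F)+o(n)$. ∎

### 6.3. The limit

**Theorem 14.** *There is a continuous increasing bijection $u\mapsto\nu$ from $(0,1]$ to $(1/2,1]$ with the following properties. Draw a plane bipolar orientation with $n$ edges with probability proportional to $u^{\mathrm{lop}(O)}$, and let $Z$ be its walk. Then, in law for the uniform topology,*
$$\big(n^{-1/2}Z_{\lfloor\sigma(n-1)\rfloor}\big)_{0\le\sigma\le1}\longrightarrow\kappa^{-1/2}\,\mathbf e ,$$
*where $\kappa>0$ and $\mathbf e$ is the Brownian excursion in the quadrant with correlation $\frac1{2\nu^2}-1$. Moreover, for some $c>0$,*
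$$B_n(u)\sim c\,\Big(\frac{(1+\nu)^3}{\nu}\Big)^n\,n^{-1-\pi/\theta},\qquad\theta=2\arcsin\frac1{2\nu}.$$

*Proof.* Fix $0<\sigma_1<\dots<\sigma_m<1$, and let $n_j=\lfloor\sigma_jn\rfloor$. Let $F$ be a product of bounded Lipschitz functions of the positions at the times $\sigma_j$. By tightness, we may evaluate them at the times $n_j/n$. Let $I(F)$ be the integral of $F$ against (2), with all durations divided by $\kappa$.

Expand $\mu_n(F)$ over marked patterns, as in Proposition 5, with nested marks already summed inside each block. Each time $n_j$ is *covered* by the unique compound step that starts at or before it and ends after it. Summing over all other compound steps writes $\mu_n(F)$ as $n^{1+\beta}$ times a sum of terms
$$\big(P_{N_0}T_1P_{N_1}\cdots T_{m'}P_{N_{m'}}\big)(0,0),\qquad m'\le m.$$
Each $T_i$ comes from a covering step. It is a shift, multiplied by the weight of that step and by the factors of $F$ that it covers.

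Let $b_N$ be the total absolute tilted weight, at $t=t_*$, of compound steps of length $N$. Blocks of length $N$ have total weight $O(N^{-1-\beta})$, by Lemma 12(b). The number of blocks in a compound step has a geometric tail, with ratio
$$\frac{|s_*|r^2}{(1-r)^2}=\frac{1-\nu}\nu<1 .$$
The standard convolution bound then gives $b_N=O(N^{-1-\beta})$. It also shows that the steps with no block of length at least $N-K$ have weight at most $\epsilon_KN^{-1-\beta}$, where $\epsilon_K\to0$ as $K\to\infty$. Since $\beta>1$, both $\sum Nb_N$ and $\sum a_N$ are finite.

Call a step *long* if its length is at least $\eta n$, where $\eta$ is smaller than half of every gap between $0,\sigma_1,\dots,\sigma_m,1$. There are three cases.

*No covering step is long.* Then $m'=m$ and all $N_i$ are of order $n$. By Lemma 12(a,b), dominated convergence applies to the sum over the covering steps and their offsets. A step of length $N$ covers a given time in $N$ ways, and the signed weights multiplied by $N$ add up to $\kappa$. By Lemma 12(c), this case contributes $\kappa A'^2I(F)+o(1)$.

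*There are several covering steps, and one is long.* Sum $a_{N_0}b_N$ over the start and end times of the first covering step. This gives $O(n^{-(1+\beta)/2})$ for short steps and $O(n^{-\beta})$ for long ones. The same holds for the last covering step. An intermediate step gives $O(1)$ if short and $O(n^{1-\beta})$ if long. This case therefore contributes $O(n^{(1-\beta)/2})$.

*One long step covers all the times.* Since $\sum a_N<\infty$, up to an arbitrarily small error the walk consists of one marked block and a bounded number of other steps. Record the two flanking steps by their reduced values. The surrounding steps then do not depend on the block, and they shift it by $O(1)$ in space and time. The block is an excursion with its first and last steps removed. By tightness, this case contributes
$$\sum_dc_d\,\mu_{n-d}(F)+o(1),$$
where $\sum_d|c_d|<\infty$ and the sum may be truncated at a large constant. Distinguishing one block amounts to differentiating $R(0,0)=1+t+tW$ in $s$. Hence $\sum_dc_d=(u-1)\partial_sW=1-J$, evaluated at $(t_*,s_*)$.

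Adding the three cases and using the second part of Lemma 13, we obtain
$$J\,\mu_n(F)\longrightarrow\kappa A'^2\,I(F).$$
Here $J\ge1$, $\kappa>0$ and $A'\neq0$. With tightness, $\mu_n$ converges to a nonzero multiple of the law of $\kappa^{-1/2}\mathbf e$. Normalizing, and using Fact 2 and Lemma 3, gives the convergence in law. Taking total masses gives the asymptotic formula.

It remains to study $u\mapsto\nu$. Since $0\le\mathrm{lop}(O)\le n$, the growth rate $(1+\nu)^3/\nu$ is continuous and nondecreasing in $u$, and hence so is $\nu$. The map is injective, because
$$u=1+\frac{\nu(\nu-1)}{W\big(\nu/(1+\nu)^3,\ \nu(\nu-1)\big)}. \tag{14}$$
Clearly $\nu=1$ at $u=1$. For $u<1$ we have $D_0(t_c)\le D(t_c)=\nu(1-\nu)/(1-u)$. So the limit of $\nu$ as $u\to0$ satisfies $D_0(t_c)\le\nu(1-\nu)$. By Fact 1 and (11), this forces the limit to be $1/2$. ∎

**Remark.** The parameter $\nu$ is determined by (14), in which $W$ is the explicit integral given by (10); we have no closed form for it. As $u\to0$ the growth rate tends to Tutte's value $27/4$. The exponent, however, tends to $2$ and not to $5/2$. Thus an arbitrarily small weight on LOPs moves non-separable maps from the exponent of $\gamma=\sqrt{8/3}$ to that of a value of $\gamma$ close to $2$. Theorem 14 concerns the encoding walk, and says nothing about graph distances. The range $u>1$, where the weights are no longer submultiplicative, is not treated here.
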